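\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ba}{{\boldsymbol\alpha}}
\newcommand{\bb}{{\boldsymbol\beta}}
\newcommand{\bp}{{\boldsymbol\varphi}}
\newcommand{\bd}{{\mathbf d}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\Fp}{{\mathbb F}_p}
\newcommand{\eps}{\varepsilon}
\newcommand{\da}{\,d\ba}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title[Arbitrary systems of powers]{On arbitrary systems of powers:\\ strongly diagonal behaviour\\ via matrix congruencing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k_1<\dots<k_t$ be natural numbers with sum $K$. We prove that the associated Weyl sum over smooth numbers has square-root cancellation in its $2s$-th moment whenever $s\le\frac12K-2t$. The conjectured range is $s\le K$, whereas decoupling and efficient congruencing give $s\le\frac12t(t+1)$ however large the exponents may be. The proof replaces translation invariance by an iteration on matrices of exponential sums.
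\end{abstract}
\maketitle

\section{Introduction}
Ford and Wooley \cite{FW} established strongly diagonal behaviour in Vinogradov's mean value theorem for half of the conjectured range, and the whole range is now known \cite{BDG,W16,W19}. These results rest on the translation invariance of Vinogradov's system, and much less is understood in its absence. We prove an analogue of the Ford--Wooley theorem for every system of distinct powers, with the variables restricted to a set of positive density.

Let $t\ge2$, let $k_1<\dots<k_t=k$ be natural numbers, and put
$$K=k_1+\dots+k_t.$$
The system
\begin{equation}\label{1.1}
\sum_{i=1}^s(x_i^{k_j}-y_i^{k_j})=0\qquad(1\le j\le t)
\end{equation}
has $\gg P^s+P^{2s-K}$ solutions in any subset of $[1,P]\cap\mathbb Z$ of positive density. One expects that it has $O(P^{s+\eps})$ solutions for all $s\le K$.

For general exponents this is known when $s\le\frac12t(t+1)$ (see \cite[Corollary 1.2]{W19}), a range which takes no account of the degrees. More is available for systems close to Vinogradov's \cite{BW}, and Wooley \cite{W26} has recently settled the main conjecture for one such system. The determinant method gives diagonal behaviour once the product of the degrees is super-exponentially large in terms of $s$ (see \cite{SW}).

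When the degrees are large, the strongest estimates concern variables in the set of smooth numbers
$$\A(P,R)=\{x\in[1,P]\cap\mathbb Z:\ p\mid x\Rightarrow p\le R\}.$$
Their use goes back to Vaughan \cite{V89}, was extended to systems by Wooley \cite{W97}, and underlies the linear bound of Chow and Dietmann \cite{CD} in Waring's problem. These methods give exponents that approach the diagonal one (see \cite{W94}) without attaining it. We attain it in about half of the conjectured range.

Write $e(z)=e^{2\pi iz}$, and let $\oint$ denote integration over $(\mathbb R/\mathbb Z)^t$.

\begin{theorem}\label{T1}
Suppose that $0<s\le\frac12K-2t$. For each $\eps>0$ there is an $\eta>0$ such that
$$\oint\Bigl|\sum_{x\in\A(P,P^\eta)}e(\alpha_1x^{k_1}+\dots+\alpha_tx^{k_t})\Bigr|^{2s}\da\ll P^{s+\eps}.$$
\end{theorem}

For integral $s$, this moment counts the smooth solutions of \eqref{1.1}. The range exceeds $\frac12t(t+1)$ as soon as $K>t^2+5t$. For fixed $t$ it grows linearly with the degrees, and for the exponents $k_j=j^2$ it is about $t^3/6$, in place of $t^2/2$. We do not reach $s=K$, nor do we bound the number of solutions of \eqref{1.1} in unrestricted integers. There is, however, a consequence in which smoothness plays no part, and which is sharp apart from $\eps$.

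\begin{corollary}\label{C2}
Let $s$ be a natural number with $s\le\frac12K-2t$, and let $\eps>0$. As $x_1,\dots,x_s$ run over the natural numbers up to $P$, the vector
$$\bigl(x_1^{k_j}+\dots+x_s^{k_j}\bigr)_{1\le j\le t}$$
takes $\gg P^{s-\eps}$ distinct values.
\end{corollary}

Since $\A(P,P^\eta)$ has $\gg_\eta P$ elements, this follows from Theorem \ref{T1} by Cauchy's inequality.

Theorem \ref{T1} comes from a more precise estimate, in which the powers may be replaced by polynomials having the same orders of vanishing at the origin. Fix $d\ge k$ and non-zero integers $a_1,\dots,a_t$. Let $\Phi$ be the set of tuples $\bp=(\varphi_1,\dots,\varphi_t)$ of integral polynomials of degree at most $d$ with
$$\varphi_j(x)\equiv a_jx^{k_j}\pmod{x^{k_j+1}}\qquad(1\le j\le t).$$
Let $t_i$ be the number of indices $j$ with $k_j\ge i$. Thus
$$t=t_1\ge\dots\ge t_k=1,\qquad t_{k+1}=0,\qquad t_1+\dots+t_k=K.$$

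\begin{theorem}\label{T3}
Let $s$ be a real number satisfying
\begin{equation}\label{1.2}
s\ge2t,\qquad k(s-t)\ge4(s-1)
\end{equation}
and
\begin{equation}\label{1.3}
\sum_{i=1}^k\frac{t_i}{s-t_i}\ge\frac{2s}{s-t}.
\end{equation}
Then for each $\eps>0$ one has
$$\oint\Bigl|\sum_{x\in\A(P,R)}c_x\,e(\ba\cdot\bp(x))\Bigr|^{2s}\da\ll P^{s+\eps}R^{3ks},$$
uniformly for $P\ge1$, $R\ge2$, $\bp\in\Phi$ and $|c_x|\le1$.
\end{theorem}

When the exponents are close together, the loss of $2t$ in Theorem \ref{T1} can be reduced or removed. For the pair $(k-1,k)$ with $k\ge6$, for instance, the hypotheses hold with $s=k-1=\lfloor K/2\rfloor$.

To deduce Theorem \ref{T1}, we may assume by \cite[Corollary 1.2]{W19} and H\"older's inequality that $K>t^2+5t$. As $K\le tk-\frac12t(t-1)$, this forces $k\ge8$. Again by H\"older's inequality, it suffices to treat $s=\max\{2t,\frac12K-2t\}$, for which \eqref{1.2} holds. The sum in \eqref{1.3} is at least $K/(s-1)$, so we need only check that
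$$K(s-t)\ge2s(s-1).$$
For $s=2t$ this follows from $t^2+5t\ge8t-4$. For $s=\frac12K-2t\ge2t$ one has $K(s-t)-2s^2=t(K-8t)\ge0$. Theorem \ref{T3} therefore applies, and we take $R=P^\eta$ with $\eta$ small.

The proof of Theorem \ref{T3} occupies \S\S2 to 6. As in \cite{V89}, we extract a prime factor $p$ from most of the variables, so that the others satisfy congruences to the moduli $p^{k_j}$. In efficient congruencing \cite{W12,FW}, the resulting residue classes are translated back to the origin, and this is impossible here. We store the classes instead as the row and column indices of a matrix, enlarging the shorter side at each step. A square matrix of order $Q$ built from $P$ random terms has singular values of size $(P/Q)^{1/2}$. Recording a congruence modulo $p^i$ on one side should thus save $p^{i/4}$, against $p^{i/2}$ for restriction to a single class. This accounts for the factor $\frac12$ in our range.

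The use of nearly square matrices is suggested by the unfolding method for tensors \cite{RM}, and matrix coefficients also appear in the theory of non-commutative $\Lambda(p)$ sets \cite{H}. To make use of all $t$ equations we work with the Schatten exponent $2s/t$, and we lift the congruences one power of $p$ at a time. The latter argument borrows the broad--narrow decomposition of Bourgain and Guth \cite{BG}, and the use of transversality between successive scales from \cite{BDG,W19}.

\section{Preliminaries}
Fix $\eps>0$ and a number $s$ satisfying \eqref{1.2} and \eqref{1.3}. Implicit constants depend at most on $s$, $d$, $\eps$ and the $a_j$. Put
\begin{equation}\label{2.1}
q=\frac{2s}t\ge4,\qquad\nu=\frac12-\frac1q=\frac{s-t}{2s},\qquad\vartheta=\frac2{q-2}=\frac t{s-t}.
\end{equation}
For a matrix $Y$, let $\|Y\|_b$ denote the $\ell^b$ norm of its singular values. We use H\"older's inequality and the three lines theorem for these norms (see \cite[Chapter 2]{Si}). For a matrix-valued function, write
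$$\|Y\|_{a,b}=\Bigl(\oint\|Y(\ba)\|_b^a\da\Bigr)^{1/a}.$$

Our first lemma passes from these norms to a Hilbert space norm.

\begin{lemma}\label{L2.1}
Let $G$ be a matrix, and put $h=\|G\|_q$. Define $w=(GG^*/h^2)^{(q-2)/4}$ when $h\ne0$, and $w=0$ otherwise. Then for every matrix $Y$ with the same number of rows as $G$, one has
$$\|wY\|_2\le\|Y\|_q\qquad\text{and}\qquad\|G^*Y\|_{q/2}\le h\,\|wY\|_2^\vartheta\,\|Y\|_q^{1-\vartheta}.$$
\end{lemma}

\begin{proof}
We may assume that $h\ne0$. Since $\|w\|_{2q/(q-2)}=1$, the first bound is H\"older's inequality. For the second, consider $w^zY$, with $w^z$ taken to vanish on the kernel of $w$. One has $\|w^zY\|_q\le\|Y\|_q$ when $\operatorname{Re}z=0$, and $\|w^zY\|_2=\|wY\|_2$ when $\operatorname{Re}z=1$. As $(1-\vartheta)/q+\vartheta/2=2/q$, the three lines theorem gives
$$\|w^\vartheta Y\|_{q/2}\le\|wY\|_2^\vartheta\|Y\|_q^{1-\vartheta}.$$
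Finally $hw^\vartheta=(GG^*)^{1/2}$, so $hw^\vartheta Y$ and $G^*Y$ have the same non-zero singular values.
\end{proof}

Fix $R\ge2$. A \emph{configuration} consists of
\begin{itemize}
\item a real number $P\ge1$ and a tuple $\bp\in\Phi$;
\item natural numbers $Q_0,Q_1,Q_2$ with
$$Q_0\le P,\qquad Q_0\mid Q_1,\qquad Q_0\mid Q_2,\qquad R^{-k}\le Q_1/Q_2\le R^k;$$
\item coefficients $|c_x|\le1$, supported on those $x\in\A(P,R)$ which lie in one residue class modulo $Q_0$.
\end{itemize}
Its \emph{matrix} $F(\ba)$ has rows indexed by the residues $u$ modulo $Q_1$, columns indexed by the residues $v$ modulo $Q_2$, and entries
$$\sum_{\substack{x\equiv u\ (\mathrm{mod}\ Q_1)\\ x\equiv v\ (\mathrm{mod}\ Q_2)}}c_x\,e(\ba\cdot\bp(x)).$$
We put $Q=(Q_1Q_2)^{1/2}$, and measure $F$ against
\begin{equation}\label{2.2}
\N=P^\eps(P/Q_0)^{1/q}\max\{1,P/Q\}^\nu.
\end{equation}

Given $X\ge1$, let $D$ be the supremum of $\|F\|_{2s,q}/\N$ over all configurations with $P\le X$. It is finite, because $\|F(\ba)\|_q\le P$ and $\N\ge1$. We shall prove that, uniformly in $X$,
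\begin{equation}\label{2.3}
D\ll R^{3k/2}.
\end{equation}
When $Q_0=Q_1=Q_2=1$, the matrix is the exponential sum of Theorem \ref{T3} and $\N=P^{1/2+\eps}$. Since $\eps$ is arbitrary, that theorem follows from \eqref{2.3}.

\begin{lemma}\label{L2.2}
If $Q\ge PR^{-k}$, then $\|F\|_{2s,q}\le4R^{3k/2}\N$.
\end{lemma}

\begin{proof}
Here $Q_1,Q_2\ge PR^{-3k/2}$, so at most $2R^{3k/2}$ integers $x$ contribute to any row or column. By Schur's test, the operator norm of $F(\ba)$ is at most $2R^{3k/2}$. Its rank is at most the number of integers $x$ occurring, which is at most $2P/Q_0$. The bound follows.
\end{proof}

From here to the end of \S5 we consider one configuration, with
\begin{equation}\label{2.4}
P\le X,\qquad Q<PR^{-k},\qquad Q_2\le Q_1,
\end{equation}
and one prime $p$, with
\begin{equation}\label{2.5}
\max\{kd,|a_1|,\dots,|a_t|\}<p\le R,\qquad p\nmid Q_1Q_2.
\end{equation}
We write $\Delta=D\N$. Let $G$ be any matrix formed from $F$ by retaining only a set of terms $x$ that are all divisible by $p$. Let $F_i(\ba;\zeta)$ be formed by retaining the terms with $x\equiv\zeta\pmod{p^i}$. Finally, let $\widetilde F_i$ be the matrix obtained by placing the $p^i$ matrices $F_i(\,\cdot\,;\zeta)$ side by side.

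\begin{lemma}\label{L2.3}
For every residue $\xi$ modulo $p$, and for $1\le i\le k$, one has
\begin{align}
\|G\|_{2s,q}&\le\Delta p^{-1/2-\eps},\label{2.6}\\
\|F_1(\,\cdot\,;\xi)\|_{2s,q}&\le\Delta p^{-1/2},\label{2.7}\\
\|\widetilde F_i\|_{2s,q}&\le\Delta p^{-i\nu/2}.\label{2.8}
\end{align}
\end{lemma}

\begin{proof}
In $G$, substitute $x=py$. The polynomials $p^{-k_j}\varphi_j(py)$ form a tuple in $\Phi$, and the map $\alpha_j\mapsto p^{k_j}\alpha_j$ preserves measure. Since $p\nmid Q_1Q_2$, the substitution merely permutes rows and columns, and $y$ lies in one class modulo $Q_0$. Thus $G$ has the norm of a configuration with parameters $(P/p,Q_0,Q_1,Q_2)$.

By the Chinese Remainder Theorem, the matrices $F_1(\,\cdot\,;\xi)$ and $\widetilde F_i$ are those of configurations with respective parameters
$$(P,pQ_0,pQ_1,pQ_2)\qquad\text{and}\qquad(P,Q_0,Q_1,p^iQ_2),$$
up to the order of rows and columns and the insertion of zero rows and columns.

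By \eqref{2.4}, all three sets of parameters are admissible, and in each the maximum in \eqref{2.2} is attained by its second term. The three bounds follow from the definition of $D$, since $1/q+\nu=1/2$.
\end{proof}

\section{Auxiliary systems of congruences}
For $1\le u\le t$ and $\xi\in\Fp$, put
$$\bd_u(\xi)=\bigl(\varphi_j'(\xi)\bigr)_{t-u<j\le t}\in\Fp^u.$$

\begin{lemma}\label{L3.1}
A proper subspace of $\Fp^u$ contains $\bd_u(\xi)$ for at most $d$ values of $\xi$.
\end{lemma}

\begin{proof}
By \eqref{2.5}, the reductions of the $\varphi_j'$ modulo $p$ vanish at the origin to the distinct orders $k_j-1$. Any non-trivial linear combination of them is therefore a non-zero polynomial of degree less than $d$.
\end{proof}

Unlike Vinogradov's system, ours may have singular solutions with distinct coordinates. The next lemma shows that these do no harm modulo $p$.

\begin{lemma}\label{L3.2}
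For any vectors $v_\xi$ $(\xi\in\Fp)$ in a Hilbert space, one has
$$p^{-t}\sum_{\mathbf b\in\Fp^t}\Bigl\|\sum_\xi v_\xi\,e(\mathbf b\cdot\bp(\xi)/p)\Bigr\|^{2t}\ll\Bigl(\sum_\xi\|v_\xi\|^2\Bigr)^t.$$
\end{lemma}

\begin{proof}
By orthogonality, the left hand side is at most the sum of $\prod_l\|v_{z_l}\|$ over the solutions $\mathbf z\in\Fp^{2t}$ of
\begin{equation}\label{3.1}
\bp(z_1)+\dots+\bp(z_t)=\bp(z_{t+1})+\dots+\bp(z_{2t}).
\end{equation}
Given a solution, attach the vector $\bd_t(z_l)$ to each index $l\in E=\{1,\dots,2t\}$. We claim that there are a partition $E=I\sqcup J$ and subsets $I_0\subseteq I$, $J_0\subseteq J$ such that
\begin{itemize}
\item[(i)] $I_0$ and $J_0$ span the same proper subspace of $\Fp^t$;
\item[(ii)] each of $I\setminus I_0$ and $J\setminus J_0$ is linearly independent.
\end{itemize}

Choose disjoint independent sets $A,B\subseteq E$ with $|A|+|B|$ maximal. If $|A|+|B|=2t$, take $I=A$, $J=B$ and $I_0=J_0=\emptyset$. Otherwise, we use the matroid union theorem \cite[Corollary 42.1a]{Sc}, which supplies a set $Y\subseteq E$ with
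$$|A|+|B|=|E\setminus Y|+2\operatorname{rank}Y.$$
Then $\operatorname{rank}Y<t$. The equality also forces $E\setminus Y\subseteq A\cup B$, and shows that both $A\cap Y$ and $B\cap Y$ have the same span as $Y$. The claim follows with $J=B$, $I=E\setminus B$, $I_0=I\cap Y$ and $J_0=J\cap Y$.

Fix one of the $O(1)$ choices for $(I,J,I_0,J_0)$, and let $\mathcal Z$ be the set of solutions satisfying (i) and (ii). Suppose that the $z_l$ with $l\in I$ are prescribed. By (i) and Lemma \ref{L3.1}, there are $O(1)$ choices for the $z_l$ with $l\in J_0$. By (ii), the remaining $n=|J\setminus J_0|$ unknowns form a non-singular solution of some $n$ of the equations \eqref{3.1}. A system of $n$ equations of degree at most $d$ in $n$ unknowns has at most $d^n$ such solutions (see \cite[Theorem 1]{W96}). Hence the coordinates in $I$ determine an element of $\mathcal Z$ up to $O(1)$ possibilities, and by symmetry so do those in $J$. Cauchy's inequality now gives
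$$\sum_{\mathcal Z}\prod_{l\in E}\|v_{z_l}\|\le\Bigl(\sum_{\mathcal Z}\prod_{l\in I}\|v_{z_l}\|^2\Bigr)^{1/2}\Bigl(\sum_{\mathcal Z}\prod_{l\in J}\|v_{z_l}\|^2\Bigr)^{1/2}\ll\Bigl(\sum_\xi\|v_\xi\|^2\Bigr)^t.\qedhere$$
\end{proof}

\section{The conditioning process}
For $1\le i\le k$, define the finite group
$$V_i=\{\bb\in(\mathbb R/\mathbb Z)^t:\ p^{\min\{i,k_j\}}\beta_j=0\ \ (1\le j\le t)\},$$
and let $\mathbb E_i$ denote averaging over translation by $V_i$. Note that $V_1\subseteq\dots\subseteq V_k$.

When $p\mid x$ one has $p^{k_j}\mid\varphi_j(x)$, and so $G$ is invariant under $V_k$. The same is true of the functions $h(\ba)$ and $w(\ba)$ attached to $G(\ba)$ in Lemma \ref{L2.1}. Put
$$g_i(\ba;\zeta)=w(\ba)F_i(\ba;\zeta),\qquad S_i(\ba;\xi)=\sum_{\substack{\zeta\ (\mathrm{mod}\ p^i)\\ \zeta\equiv\xi\ (\mathrm{mod}\ p)}}\|g_i(\ba;\zeta)\|_2^2.$$
Translation by $\bb\in V_i$ multiplies $g_i(\ba;\zeta)$ by $e(\bb\cdot\bp(\zeta))$. Thus $S_i(\,\cdot\,;\xi)$ is invariant under $V_i$. We often omit the argument $\ba$.

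\begin{lemma}\label{L4.1}
Let $1\le i<k$ and $u=t_{i+1}$. If $\bd_u(\xi_1),\dots,\bd_u(\xi_n)$ are linearly independent, then
$$\mathbb E_{i+1}\prod_{l=1}^nS_i(\xi_l)=\prod_{l=1}^nS_{i+1}(\xi_l).$$
\end{lemma}

\begin{proof}
Write $\bb\in V_{i+1}$ in the form $\beta_j=b_j/p^{i+1}$. Then $p\mid b_j$ for $j\le t-u$, while $\mathbf b=(b_j)_{j>t-u}$ is uniformly distributed in $\Fp^u$. For an integer $\zeta\equiv\xi\pmod p$, Taylor's formula gives
$$g_i(\ba+\bb;\zeta)=e(\bb\cdot\bp(\zeta))\sum_{y=1}^pe\bigl(y\,\mathbf b\cdot\bd_u(\xi)/p\bigr)\,g_{i+1}(\ba;\zeta+p^iy).$$
Hence $S_i(\ba+\bb;\xi)$ depends on $\bb$ only through the residue $\mathbf b\cdot\bd_u(\xi)$. By Parseval's identity, its mean over the $p$ values of this residue is $S_{i+1}(\ba;\xi)$. The residues $\mathbf b\cdot\bd_u(\xi_l)$ are independent and uniformly distributed, and the lemma follows.
\end{proof}

To be able to apply Lemma \ref{L4.1} at every level, we set aside a few dominant classes. Let $Z_k$ be the set of zeros of $\varphi_t'$ in $\Fp$. For $i=k-1,\dots,1$, form $Z_i(\ba)$ by adjoining to $Z_{i+1}(\ba)$ the $d$ classes $\xi\notin Z_{i+1}(\ba)$ for which $S_i(\ba;\xi)$ is largest, ties being broken by a fixed ordering of $\Fp$. Then $Z_i$ is measurable, is invariant under $V_i$, and has at most $kd$ elements. Define
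$$B_i=\sum_{\xi\notin Z_i}S_i(\xi),\qquad F^\flat=\sum_{\xi\notin Z_1}F_1(\xi),\qquad F^\sharp=\sum_{\xi\in Z_1\setminus Z_k}F_1(\xi),$$
so that
\begin{equation}\label{4.1}
F=F^\flat+F^\sharp+\sum_{\xi\in Z_k}F_1(\xi).
\end{equation}

\begin{lemma}\label{L4.2}
One has
\begin{align}
\mathbb E_1\|wF^\flat\|_2^{2t}&\ll B_1^t,\label{4.2}\\
\mathbb E_{i+1}B_i^{t_{i+1}}&\le B_{i+1}^{t_{i+1}}\qquad(1\le i<k),\label{4.3}\\
\oint B_i^s\da&\le\Delta^{2s}p^{-i(s-t)/2}\qquad(1\le i\le k).\label{4.4}
\end{align}
\end{lemma}

\begin{proof}
Since $Z_1$ is invariant under $V_1$, the bound \eqref{4.2} is Lemma \ref{L3.2}, applied to the matrices $g_1(\ba;\xi)$ with $\xi\notin Z_1(\ba)$.

Next put $u=t_{i+1}$. By the choice of $Z_i$, for every set $Y$ of at most $d$ classes we have
$$B_i\le\sum_{\xi\notin Z_{i+1}\cup Y}S_i(\xi).$$
Apply this $u$ times, taking $Y$ to consist of the $\xi$ for which $\bd_u(\xi)$ lies in the span of the vectors already selected. Lemma \ref{L3.1} permits this, and we obtain
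$$B_i^u\le\sum S_i(\xi_1)\cdots S_i(\xi_u),$$
summed over $\xi_1,\dots,\xi_u\notin Z_{i+1}$ with $\bd_u(\xi_1),\dots,\bd_u(\xi_u)$ independent. The range of summation is invariant under $V_{i+1}$, so \eqref{4.3} follows from Lemma \ref{L4.1}.

Finally, Lemma \ref{L2.1} gives $B_i\le\|w\widetilde F_i\|_2^2\le\|\widetilde F_i\|_q^2$. Now \eqref{4.4} follows from \eqref{2.8}, because $s\nu=(s-t)/2$.
\end{proof}

\section{The congruencing step}
We now estimate the correlation of $G$ with each part of \eqref{4.1}. The first part is the one for which all $t$ equations are used.

\begin{lemma}\label{L5.1}
One has $\|G^*F^\flat\|_{s,q/2}\ll\Delta^2p^{-1-\eps}$.
\end{lemma}

\begin{proof}
For $0\le u\le s$ put
$$I_i(u)=\oint h^{2s-2u}B_i^u\da.$$
As $h$ is invariant under $V_k$, the bounds \eqref{4.2} and \eqref{4.3} give
\begin{equation}\label{5.1}
\oint h^{2s-2t}\|wF^\flat\|_2^{2t}\da\ll I_1(t),\qquad I_i(t_{i+1})\le I_{i+1}(t_{i+1})\quad(1\le i<k).
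\end{equation}
Write $\omega_i=(s-t_i)^{-1}-(s-t_{i+1})^{-1}\ge0$. Since $t_{i+1}\le t_i<s$, H\"older's inequality shows that
$$I_i(t_i)^{1/(s-t_i)}\le I_i(t_{i+1})^{1/(s-t_{i+1})}I_i(s)^{\omega_i}\qquad(1\le i\le k).$$
We use this and \eqref{5.1} alternately, ending with $I_k(0)=\|G\|_{2s,q}^{2s}$. The outcome is
$$I_1(t)^{1/(s-t)}\le\|G\|_{2s,q}^2\prod_{i=1}^kI_i(s)^{\omega_i}.$$
By partial summation and \eqref{1.3},
$$\sum_{i=1}^k\omega_i=\frac t{s(s-t)},\qquad\sum_{i=1}^ki\omega_i=\frac1s\sum_{i=1}^k\frac{t_i}{s-t_i}\ge\frac2{s-t}.$$
Hence \eqref{2.6} and \eqref{4.4} yield
\begin{equation}\label{5.2}
I_1(t)^{1/(s-t)}\le\Delta^{2s/(s-t)}p^{-2-2\eps}.
\end{equation}

Put $m(\ba)=\max_\xi\|F_1(\ba;\xi)\|_q$. From \eqref{2.7},
\begin{equation}\label{5.3}
\oint m^{2s}\da\le\Delta^{2s}p^{1-s}.
\end{equation}
Since $\|F^\flat\|_q\le\|F\|_q+kdm$, it follows that $\|F^\flat\|_{2s,q}\ll\Delta$. By Lemma \ref{L2.1} and \eqref{2.1},
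$$\|G^*F^\flat\|_{q/2}^s\le\bigl(h^{2s-2t}\|wF^\flat\|_2^{2t}\bigr)^{s/(2s-2t)}\bigl(\|F^\flat\|_q^{2s}\bigr)^{(s-2t)/(2s-2t)}.$$
The two outer exponents are non-negative and have sum $1$. Thus H\"older's inequality, \eqref{5.1} and \eqref{5.2} give
$$\|G^*F^\flat\|_{s,q/2}\ll I_1(t)^{1/(2s-2t)}\Delta^{(s-2t)/(s-t)}\le\Delta^2p^{-1-\eps}.\qedhere$$
\end{proof}

The classes in $F^\sharp$ vary with $\ba$, which costs a small power of $p$. The equation of highest order is enough to pay for this.

\begin{lemma}\label{L5.2}
One has $\|G^*F^\sharp\|_{s,q/2}\ll\Delta^2p^{-1-\eps}$.
\end{lemma}

\begin{proof}
Put $S=\sum_{\xi\notin Z_k}S_1(\xi)$. If $\xi\notin Z_k$, then $\bd_u(\xi)\ne\mathbf 0$ for every $u$. We may therefore apply Lemma \ref{L4.1} with $n=1$ for $i=1,\dots,k-1$ in turn. With H\"older's inequality, \eqref{2.6} and \eqref{4.4}, this gives
\begin{equation}\label{5.4}
\oint h^{2s-2}S\da=\oint h^{2s-2}B_k\da\le\Delta^{2s}p^{-(s-1)(1+2\eps)-k(s-t)/(2s)}.
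\end{equation}

For $\xi\notin Z_k$ we have both $\|g_1(\xi)\|_2\le m$ and $\|g_1(\xi)\|_2^2\le S$. As $\vartheta\ge1/(s-1)$, Lemma \ref{L2.1} shows that
$$\|G^*F_1(\xi)\|_{q/2}\le h\|g_1(\xi)\|_2^\vartheta m^{1-\vartheta}\le hS^{1/(2s-2)}m^{(s-2)/(s-1)}.$$
There are at most $kd$ classes in $F^\sharp$, and so
$$\|G^*F^\sharp\|_{q/2}^s\ll(h^{2s-2}S)^{s/(2s-2)}(m^{2s})^{(s-2)/(2s-2)}.$$
From H\"older's inequality, \eqref{5.3} and \eqref{5.4}, we obtain $\|G^*F^\sharp\|_{s,q/2}\ll\Delta^2p^{-\kappa}$, where
$$\kappa=\frac12+\eps+\frac{k(s-t)}{4s(s-1)}+\frac{s-2}{2s}.$$
By \eqref{1.2}, one has $\kappa\ge1+\eps$.
\end{proof}

\begin{lemma}\label{L5.3}
One has $\|G^*F\|_{s,q/2}\ll\Delta^2p^{-1-\eps}$.
\end{lemma}

\begin{proof}
The set $Z_k$ has at most $d$ elements and does not depend on $\ba$. For each $\xi\in Z_k$, H\"older's inequality with \eqref{2.6} and \eqref{2.7} gives
$$\|G^*F_1(\xi)\|_{s,q/2}\le\|G\|_{2s,q}\|F_1(\xi)\|_{2s,q}\le\Delta^2p^{-1-\eps}.$$
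The conclusion follows from \eqref{4.1} and Lemmata \ref{L5.1} and \ref{L5.2}.
\end{proof}

\section{The iterative process}
Since the bound of Lemma \ref{L5.3} is summable over primes, the iteration reduces to a single inequality for $D$. Let $C$ be the implicit constant in that lemma. Choose an integer $p_0\ge\max\{kd,|a_1|,\dots,|a_t|\}$ so large that
\begin{equation}\label{6.1}
C\sum_{p>p_0}p^{-1-\eps}\le\tfrac14.
\end{equation}

\begin{lemma}\label{L6.1}
Every configuration with $P\le X$ and $Q<PR^{-k}$ satisfies
$$\|F\|_{2s,q}\le\bigl(\tfrac12D+O(1)\bigr)\N.$$
\end{lemma}

\begin{proof}
Interchanging $Q_1$ and $Q_2$ transposes $F$ and changes neither side. We may thus assume \eqref{2.4}. Let $\mathcal P$ be the set of primes $p$ with $p_0<p\le R$ and $p\nmid Q_1Q_2$. Write $F=F'+F''$, where $F''$ contains the terms $x$ having no prime factor in $\mathcal P$.

Every prime factor of an integer occurring in $F''$ divides $n=p_0!\,Q_1Q_2$, and $n\ll P^2$. By Rankin's method and the divisor bound, the number of such integers is at most
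$$P^{\eps/2}\prod_{p\mid n}(1-p^{-\eps/2})^{-1}\ll P^\eps.$$
Each contributes a matrix of norm at most $1$, whence $\|F''\|_{2s,q}\ll\N$.

The matrix $F'$ belongs to a configuration with the same parameters as $F$. Write $F'=\sum_{p\in\mathcal P}G_p$, where $G_p$ contains the terms $x$ whose largest prime factor in $\mathcal P$ is $p$. Lemma \ref{L5.3} applies to each pair $G_p$, $F'$. By the triangle inequality and \eqref{6.1},
$$\|F'\|_{2s,q}^2=\|(F')^*F'\|_{s,q/2}\le\sum_{p\in\mathcal P}\|G_p^*F'\|_{s,q/2}\le\tfrac14(D\N)^2.$$
The lemma follows on adding the bounds for $F'$ and $F''$.
\end{proof}

Lemmata \ref{L2.2} and \ref{L6.1} show that
$$D\le\max\bigl\{4R^{3k/2},\ \tfrac12D+O(1)\bigr\}.$$
As $D$ is finite, we conclude that $D\ll R^{3k/2}$, with a constant independent of $X$. This is \eqref{2.3}, and the proof of Theorem \ref{T3} is complete.

\end{document}
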